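# Particle Horizons and Mixmaster Oscillations for Bianchi IX Spacetimes with Collisionless Matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the singularity of Bianchi IX solutions of the Einstein–Vlasov system. Every non-vacuum solution, with no further symmetry or genericity assumption, has particle horizons, and its normalized spatial curvature approaches the set of Bianchi types I and II. For every initial distribution function we construct solutions whose oscillations follow a prescribed orbit of the Kasner map. Under reflection symmetry such solutions have positive measure, and the lengths of their eras obey the Gauss–Kuzmin law and a renewal-type limit theorem.

## 1. Introduction.

### 1.1. Main Results.

Let $\sigma^1,\sigma^2,\sigma^3$ be a left-invariant coframe on $S^3=SU(2)$, with $d\sigma^1=-\sigma^2\wedge\sigma^3$ and cyclically. A Bianchi IX solution of the Einstein–Vlasov system consists of a metric
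$$-dt^2+g_{ij}(t)\,\sigma^i\sigma^j$$
and a distribution function $f(t,p)\ge0$ of particles with mass $m\ge 0$ and momentum $p_i\sigma^i$. We assume that $f(t_0,\cdot)$ is $C^1$, compactly supported and not identically zero. If $m=0$, we also assume that it vanishes near $p=0$.

Let $x_1\ge x_2\ge x_3$ be the eigenvalues of the matrix $g$, let $\rho$ be the energy density, and put
$$V=\sqrt{\det g},\qquad K=\tfrac12g^{-1}\dot g,\qquad N_i=\frac{x_i}{\dot V},\qquad \Omega=\frac{3\rho}{(\operatorname{tr}K)^2}.$$
We suppose that $\dot V(t_0)>0$; collapsing solutions are covered by reversing time. The solution then ends at a finite time in the past, which we take to be $t=0$.

**Theorem 1.1.** *Every such solution has the following properties as $t\to0$.*

*(i) For all small $t$, with $C$ depending only on $f(t_0,\cdot)$,*
$$\int_0^t\frac{dt'}{\sqrt{x_3(t')}}\le C\,\dot V(t).$$

*(ii) $V\to0$ and $\dot V\to0$.*

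*(iii) The quadratic form $V^2g^{-1}$ is eventually monotone and tends to $0$. Moreover $N_1N_2+N_2N_3+N_3N_1\to0$.*

*(iv) The distribution function $f(t,\cdot)$ has a weak limit.*

By (i), a past-directed causal curve starting at time $t$ has spatial length at most $C\dot V(t)$ in the fixed round metric $\sum(\sigma^i)^2$. By (ii), this bound tends to zero. Thus particle horizons always form. Part (ii) also excludes a singularity with the Kasner behavior $V\sim ct$.

To describe the oscillations, put $A=\sqrt{x_1x_2}$ and $v=V(\operatorname{tr}K-K)$. A time at which $A\le\frac12$, $x_1^2\ge A$ and $\dot x_1=0$ will be called a *bounce*. At a bounce, let $r^2\ge s^2$ be the eigenvalues of the compression of $v$ to the plane orthogonal to the eigenvector of $x_1$. They are positive near the singularity, and $r/s$ is the parameter of Belinskii, Khalatnikov and Lifshitz.

For irrational $\theta=[a_1,a_2,\dots]\in(0,1)$, consider the orbit of the *Kasner map*
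$$u_0=\frac1\theta,\qquad u_{n+1}=\max\Big\{u_n-1,\ \frac1{u_n-1}\Big\}.$$
We say that a solution *follows $\theta$* if its bounces form a sequence $t_0>t_1>\dots\to0$, if $r(t_n)/s(t_n)-u_n\to0$, and if $\Omega\to0$ as $t\to0$. For $B\ge 10$ let
$$\mathcal D_B=\{\theta:\ a_k\le Bk^2\text{ for all }k\},\qquad I_B=\Big[\frac1{10B},\,1-\frac1{10B}\Big].$$
Let $\mathcal F_M$ be the class of distribution functions supported in $|p|\le M$ with $f\le M$ and $\int f\,dp\ge1/M$.

**Theorem 1.2.** *Given $m$, $M$ and $B$, there is $A_B>0$ with the following property. Consider a continuous path of initial data posed at a bounce, with $f\in\mathcal F_M$, $A\le A_B$ and $1/B\le r\le1$, along which $s/r$ takes every value in $I_B$. Then for every $\theta\in\mathcal D_B$ the path contains a solution which follows $\theta$.*

Such paths exist for every $f$ (Remark 4.1).

Call the data *reflection symmetric* if $g$ and $K$ are diagonal and $f$ is invariant under the half-turns about the three axes. For a given $f$, the reflection symmetric data at a bounce are parametrized by $r$, $x_2$, $x_3$ and $\zeta=s/r$.

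**Theorem 1.3.** *Fix a reflection symmetric $f\in\mathcal F_M$, a number $r\in[1/B,1]$, and $x_3\le x_2$ small enough in terms of $m,M,B$. There is a map $\zeta:\mathcal D_B\to I_B$ such that the solution with parameter $\zeta(\theta)$ follows $\theta$, and*
$$\Big|\frac{\zeta(\theta)-\zeta(\theta')}{\theta-\theta'}-1\Big|\le\frac1B\qquad(\theta\ne\theta').$$
*In particular, $Z=\zeta(\mathcal D_B)$ has Lebesgue measure at least $1-5/B$.*

### 1.2. Background and Applications.

The oscillatory picture is due to Belinskii, Khalatnikov and Lifshitz [3] and to Misner [13], who proposed that Bianchi IX spacetimes have no horizons. For the general conjecture, see the survey [21] and the recent preprint [23].

For vacuum and orthogonal perfect fluids, Ringström [20] proved the attractor theorem, of which Theorem 1.1(iii) is an analogue; see also [9]. Vacuum solutions following orbits of the Kasner map were constructed in [1, 11, 15], and results with fluids and magnetic fields are in [12]. Béguin and Dutilleul [2] showed that such vacuum solutions have positive measure. Brehm [4] proved that almost every vacuum solution has horizons, and he expects this to fail for Baire generic data. Theorem 1.1 shows that there are no exceptions once any collisionless matter is present.

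For the Einstein–Vlasov system, curvature blow-up was proved by Rendall [16]. The dynamics near the singularity has been analysed for Bianchi type I [17, 8] and for locally rotationally symmetric models [18, 19, 5]. In these cases the Vlasov equation is solved explicitly and the problem becomes finite dimensional. For locally rotationally symmetric type IX, Calogero and Heinzle [5] found that generic solutions approach a heteroclinic cycle which is absent in vacuum. So collisionless matter cannot always be neglected. We know of no earlier result on horizons or on Mixmaster oscillations for the general type IX system, in which $f$ remains an unknown.

Theorem 1.3 allows one to apply the ergodic theory of continued fractions to actual solutions, as was done heuristically for vacuum in [10]. Divide the bounces of a solution following $\theta$ into consecutive *eras* of lengths $a_1,a_2,\dots$

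**Corollary 1.1.** *Let $\zeta$ be uniformly distributed in $Z$. Almost surely, the eras of length $j$ have frequency $\log_2\big(1+\frac1{j(j+2)}\big)$. If $k_R$ is the first era containing a bounce with $s\le1/R$, then*
$$\lim_{R\to\infty}\mathbb P\{a_{k_R}=j\}=\frac{12}{\pi^2}\int_{1/(j+1)}^{1/j}\frac{\ln(1/\alpha)}{1+\alpha}\,d\alpha .$$

### 1.3. Outline.

The Vlasov flow preserves volume in momentum space, so a fixed fraction of the particles is always blue-shifted along the shortest axis. Near the singularity their energy dominates the positive part of the spatial curvature. It also dominates the coordinate speed of light. The equations are set up in §2, and Theorem 1.1 is deduced from these two facts in §3.

In §4 the passage from one bounce to the next is compared with one step of the Euclidean algorithm. The remaining results are proved in §5, using an estimate whose proof is postponed to §6. The scheme of a one-step estimate followed by a topological argument, under a polynomial bound on $a_k$, was used in vacuum by Reiterer and Trubowitz [15].

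## 2. Definitions.

### 2.1. The Einstein–Vlasov system.

Let $S$ be the mixed stress tensor. In units $8\pi G=1$, the evolution equation and the Hamiltonian constraint are (see [16])
$$\dot K+(\operatorname{tr}K)K=-\mathrm{Ric}+S+\tfrac12(\rho-\operatorname{tr}S),\qquad \operatorname{tr}\mathrm{Ric}+(\operatorname{tr}K)^2-\operatorname{tr}K^2=2\rho .$$
The matrix $V^2\mathrm{Ric}$ has the same eigenvectors as $g$, with eigenvalues $\frac12\big(x_1^2-(x_2-x_3)^2\big)$ and cyclically.

As in [3], we use the time $d\tau=-dt/V$, which increases toward the singularity. A prime denotes $d/d\tau$. Put
$$h=\operatorname{tr}v=2\dot V,\qquad\Gamma=V^2g^{-1},\qquad E=\sqrt{m^2V^2+p^T\Gamma p},$$
$$U=V^2\rho=\int Ef\,dp,\qquad\Sigma=V^2S=\int\frac{\Gamma pp^T}{E}f\,dp .$$
The evolution equations become
$$g'=g(2v-h),\qquad\Gamma'=-2v\Gamma,\qquad V'=-\tfrac12hV, \tag{1}$$
$$v'=(\operatorname{tr}g)\,g-2g^2-U+\Sigma . \tag{2}$$
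The function $f$ is constant along the characteristics
$$p'=\pm\,p\times\nabla_pE. \tag{3}$$
The Hamiltonian and momentum constraints are
$$Q:=h^2-2\operatorname{tr}v^2=(x_1-x_2-x_3)^2-4x_2x_3+4U, \tag{4}$$
$$v_{ab}-v_{ba}=\pm\int p_cf\,dp,\qquad\{a,b,c\}=\{1,2,3\}. \tag{5}$$
The signs in (3) and (5) will play no role.

The system is invariant under constant rotations of the frame. In particular, reflection symmetry is preserved. The matrices $v$ and $\Sigma$ are self-adjoint with respect to $g$, with $\Sigma\ge0$ and $\operatorname{tr}\Sigma\le U$. We write $v_{\min}$ for the least eigenvalue of $v$.

If particles are labelled by their initial momenta, (1)–(3) is a smooth ordinary differential equation in a Banach space. A solution continues as long as $g$, $g^{-1}$ and $v$ stay bounded.

### 2.2. Distribution functions.

The flow (3) preserves $|p|$ and Lebesgue measure, hence also the class $\mathcal F_M$. From now on $f\in\mathcal F_M$. The constants $c,C$ and those implied by $O(\cdot)$ depend only on $m$ and $M$. The constants $c_B,C_B$ may also depend on $B$.

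The eigenvalues of $\Gamma$ are $x_2x_3\le x_1x_3\le x_1x_2=A^2$, and their product is $V^4$. Hence
$$x_2x_3\le V^{4/3},\qquad V^{2/3}\le A. \tag{6}$$

**Remark 2.1.** We have $U\ge cA$, with $c$ depending only on $M$. Indeed, $E\ge A|p\cdot\xi|$, where $\xi$ is a top unit eigenvector of $\Gamma$. The slab $|p\cdot\xi|\le(4\pi M^4)^{-1}$ carries mass at most $1/(2M)$, so mass at least $1/(2M)$ lies outside it. If $A\le1$, then also $U\le CA$.

### 2.3. The Euclidean algorithm.

For $r>s>0$, let $T(r,s)$ be the pair $\{r-s,s\}$ in decreasing order, and put $\mu=\min(s,r-s)$.

Given $\theta$, let $(\bar r_n,\bar s_n)=T^n(1,\theta)$, with corresponding value $\bar\mu_n$. Then $u_n=\bar r_n/\bar s_n$. Near $(\bar r_n,\bar s_n)$ the map $T$ is given by a matrix
$$T_n=\begin{pmatrix}1&-1\\0&1\end{pmatrix}\quad\text{or}\quad T_n=\begin{pmatrix}0&1\\1&-1\end{pmatrix},$$
according to the sign of $\bar r_n-2\bar s_n$. Note that $|\bar r_n-2\bar s_n|\ge\bar\mu_{n+1}$. Put $L_n=(T_{n-1}\cdots T_0)^{-1}$. In the maximum norm, $\|L_n^{\pm1}\|\le2^n$.

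**Remark 2.2.** Let $\theta\in\mathcal D_B$. Clearly $\bar r_n\ge2^{-n}$. Step $n$ lies in an era $k\le n+1$, where $\bar r_n/\bar\mu_n\le2\max(a_k,a_{k+1})+2$. Hence
$$\bar\mu_n/\bar r_n\ge c_B(n+1)^{-2},\qquad\bar\mu_n\ge c_B4^{-n}.$$
Any two consecutive eras contain a step with $3/2\le u_j\le3$, and therefore with $\bar\mu_j\ge\bar r_j/3$. The first $k$ eras have at most $Bk^3$ steps. So at least $c_Bn^{1/3}-2$ of the first $n$ steps satisfy $\bar\mu_j\ge\bar r_j/3$.

## 3. Formation of horizons.

### 3.1. Monotonicity.

**Lemma 3.1.** *There is $V_*>0$ such that, if $V\le V_*$ and $h>0$ at $\tau=0$, then the solution exists for all $\tau\ge0$ and satisfies*
$$cA\le Q\le h^2/3,\qquad v_{\min}\ge\frac{Q}{4h},\qquad h'\le-\frac Q3 . \tag{7}$$
*Moreover $\Gamma$ decreases, $A'\le-v_{\min}A$, and $A\to0$. Once $A\le1$, we also have $x_1^2\le CQ$.*

*Proof.* By (6) and Remark 2.1, $4x_2x_3\le4V^{2/3}A\le U$ when $V\le V_*$ and $V_*$ is small. Then (4) gives
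$$Q\ge(x_1-x_2-x_3)^2+3U\ge cA. \tag{8}$$
Since $\operatorname{tr}v^2\ge h^2/3$, we have $Q\le h^2/3$. So $h$ cannot vanish, $V$ decreases, and (8) persists.

In terms of the eigenvalues of $v$, taken in any order,
$$Q=4v_iv_j-(v_l-v_i-v_j)^2. \tag{9}$$
Thus $v_iv_j\ge Q/4$ for all $i\neq j$. As $h>0$, all eigenvalues are positive and $v_{\min}\ge Q/(4h)$.

Taking the trace of (2) and using (4), we obtain
$$h'=-Q+U+\operatorname{tr}\Sigma\le-Q+2U. \tag{10}$$
With (8), this completes the proof of (7). The eigenvalues of $v$ stay in $(0,h(0))$, so by (1) the solution is global.

The form $v\Gamma$ is symmetric and at least $v_{\min}\Gamma$. Hence $\Gamma$ decreases and $A'\le-v_{\min}A$. It follows that $(1/A)'\ge c/h(0)$, so $A\to0$.

Finally, if $x_1\ge4x_2$, then $x_1^2\le4Q$ by (8). Otherwise $x_1^2\le4A^2\le CQ$ when $A\le1$. ∎

### 3.2. Principal axes.

The axes of $g$ and of $v$ need not coincide. We control their motion in two ways.

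First, let $F'=(\frac12h-v)F$ with $F^TgF=I$ initially. This relation is preserved by (1). The matrix $\tilde v=F^{-1}vF$ is symmetric and satisfies $\tilde v'=F^{-1}v'F$. The eigenvalues of $g(\operatorname{tr}g-g)$ lie in $(0,2A^2]$, so (2) gives
$$\|\tilde v'\|\le x_1^2+CA\qquad\text{when }A\le1. \tag{11}$$
The eigenvalues of $v$ move with at most this speed.

Second, the momentum constraint forces an isolated axis of $g$ to be almost an axis of $v$.

**Lemma 3.2.** *Suppose that $\gamma=\max_{b\ne a}\min(x_a/x_b,\,x_b/x_a)\le\frac12$. Let $e$ be a Euclidean unit eigenvector of $g$ for $x_a$, and put $\nu=e^Tve$. Then*
$$x_a'=x_a(2\nu-h),\qquad\nu'=e^Tv'e+O(\gamma).$$
*In a rotated frame where $g$ is diagonal, $0\le v_{ab}v_{ba}\le C\gamma$ for $b\ne a$.*

*Proof.* Rotate so that $g$ is diagonal at the given instant. The first formula follows from (1).

Since $gv$ is symmetric, $x_av_{ab}=x_bv_{ba}=:\chi_b$. By (5), $|\chi_b|\,|x_a^{-1}-x_b^{-1}|\le C$, and so $|\chi_b|\le C\min(x_a,x_b)$. Hence $v_{ab}$ and $v_{ba}$ are bounded, and their product $\chi_b^2/(x_ax_b)$ is $O(\gamma)$.

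The components of $e'$ are $e'_b=2\chi_b/(x_a-x_b)=O(\gamma)$ for $b\ne a$, and $e_a'=0$. Therefore
$$\nu'-e^Tv'e=\sum_{b\ne a}e'_b(v_{ab}+v_{ba})=O(\gamma).\qquad∎$$

We also need Perron's theorem [14]. If $X$ is a fundamental matrix of $X'=H(\tau)X$ and $H(\tau)\to H_\infty$, then $\tau^{-1}\ln\|X\|$ tends to the largest real part of an eigenvalue of $H_\infty$.

*Proof of Theorem 1.1.* The Raychaudhuri equation gives $\frac d{dt}\operatorname{tr}K\le-\frac13(\operatorname{tr}K)^2$. So the past interval of existence is finite in $t$, and on it $h>0$ and $V\le V(t_0)$.

Suppose that $V\ge V_*$ on this whole interval. Then it is also finite in $\tau$. By (4), (6) and (10),
$$h'\le4V^{4/3},\qquad 2\operatorname{tr}v^2\le h^2+4V^{4/3}.$$
The eigenvalues of $v$ are therefore bounded and the solution extends, a contradiction. Hence Lemma 3.1 applies from some time on. The limit $t\to0$ corresponds to $\tau\to\infty$, and $V\le A^{3/2}\to0$.

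Since $V/\sqrt{x_3}=A$, (7) gives
$$\int_0^t\frac{dt'}{\sqrt{x_3}}=\int_\tau^\infty A\,d\tau\le Ch(\tau),$$
which is (i). Part (iii) follows from Lemma 3.1 and the bound $N_iN_j\le4A^2/h^2\le CA$. By (3), $|p'|\le MA$. So the characteristics converge uniformly, which gives (iv).

It remains to prove that $h\to0$. By Lemma 3.1, both $Q$ and $x_1^2+A$ are integrable in $\tau$. By (11), $\tilde v$ has a limit, and at this limit $Q=0$. Suppose that $h\to h_\infty>0$, and let $\omega_1\le\omega_2\le\omega_3$ be the limits of the eigenvalues of $\frac12h-\tilde v$.

We have $F'=F(\frac12h-\tilde v)$, $x_1=\|F^{-1}\|^2$ and $x_3=\|F\|^{-2}$. Perron's theorem, applied to $F^{-1}$ and $F^T$, together with the equation for $V$, gives
$$\tau^{-1}\ln x_i\to-2\omega_i,\qquad i=1,2,3.$$
Since $x_1^2\le CQ$ is bounded, $\omega_1\ge0$. The relation $Q=0$ reads $\sum_{i<j}\omega_i\omega_j=0$. Hence $\omega_1=\omega_2=0<\omega_3$. Thus $x_1$, $x_2$ and $A$ are $e^{o(\tau)}$, while $x_3$ and $V$ decay exponentially.

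Apply Lemma 3.2 with $a=3$. In the diagonal frame,
$$e^Tv'e=x_3(x_1+x_2-x_3)-\int\frac{m^2V^2+x_2x_3p_1^2+x_1x_3p_2^2}{E}f\,dp .$$
The integral is $O(V+\sqrt{x_1x_3})$. So $\nu'$ decays exponentially, and $\nu$ converges exponentially fast. From $A^2=V^2/x_3$ we get $(\ln A)'=-\nu$, so the limit of $\nu$ is $0$. Then $\nu$ is integrable and $A$ has a positive limit. This contradicts Lemma 3.1 and proves (ii). ∎

## 4. Reduction to the Euclidean algorithm.

From now on $h(0)>0$ and $A(0)$ is small. We write $x=x_1$ and introduce
$$\mathcal A(\tau)=A(0)\exp\Big(-\int_0^\tau v_{\min}\Big),\qquad W=-\ln\mathcal A .$$
By Lemma 3.1, $A\le\mathcal A$.

### 4.1. From one bounce to the next.

Suppose that $x^2\ge A$. Then $x_2/x_1=A^2/x^2\le A$, so Lemma 3.2 applies with $a=1$ and $\gamma\le A$. Let $\lambda_1\ge\lambda_2$ be the eigenvalues of the compression of $v$ to $e^\perp$. They are at least $v_{\min}$. Put $y=\nu-\lambda_1-\lambda_2=2\nu-h$.

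By (2), both $e^Tv'e$ and $h'$ equal $-x^2+O(A)$. Hence
$$x'=xy,\qquad y'=-x^2+O(A),\qquad(\lambda_1+\lambda_2)'=O(A). \tag{12}$$
In a $g$-orthonormal frame, the entries of $v$ coupling $e$ to $e^\perp$ are $O(A^{1/2})$. Therefore
$$\operatorname{spec}v=\{\nu,\lambda_1,\lambda_2\}+O(A^{1/2}),\qquad4\lambda_1\lambda_2=x^2+y^2+O(A), \tag{13}$$
where the second formula is the constraint (4). At a bounce, $y=0$ and $(\lambda_1,\lambda_2)=(r^2,s^2)$.

**Remark 4.1.** Paths as in Theorem 1.2 are obtained as follows. Fix $f$ and $r$, let $s/r$ run over $I_B$, and take $g=\operatorname{diag}(x_1,x_2,x_3)$ with $x_2$ and $x_3/x_2$ small. The constraint (5) and the symmetry of $gv$ determine the off-diagonal entries of $v$, and the products $v_{ab}v_{ba}$ are small. Choose $v_{22}>v_{33}$ so that the lower block has eigenvalues $r^2,s^2$, and put $v_{11}=r^2+s^2$. Then (4) is a $C^1$-small perturbation of $x_1^2=4r^2s^2$. It determines $x_1$, with $|\partial\ln x_1/\partial\zeta|\le C_B$. In the reflection symmetric case $v$ is diagonal and no condition on $x_3/x_2$ is needed.

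**Lemma 4.1.** *Let $\tau_0$ be a bounce with $r\le1$ and $\mu=\min(s,r-s)\ge\varepsilon^{1/50}$, where $\varepsilon=\mathcal A(\tau_0)$ is small enough. Then there is a next bounce $\tau_1$, and*
$$|(r_1,s_1)-T(r,s)|\le\varepsilon^{1/3},\qquad W(\tau_1)\ge\Big(1+\frac{\mu^2}{20r^2}\Big)W(\tau_0). \tag{14}$$
*On $[\tau_0,\tau_1]$ we have $v_{\min}\ge\mu^2/2$, and at both endpoints $y'\le-\mu^4$. The set where $x^2\le\mathcal A$ is an interior subinterval $[\tau_-,\tau_+]$, on which*
$$\operatorname{spec}v=\{r^2,\ s^2,\ (r-s)^2\}+O(\varepsilon^{0.45}). \tag{15}$$

*Proof.* Put $\eta=\varepsilon^{0.45}$, which is much smaller than $\mu^{10}$. We work on the maximal interval starting at $\tau_0$ on which $v_{\min}\ge\mu^2/2$. There $\int\mathcal A\,d\tau\le2\varepsilon/\mu^2\le\eta^2$. Also $|y|\le h\le4r^2$.

Consider any subinterval on which $x^2\ge\mathcal A$. By (12) and (13), the quantities $\lambda_1+\lambda_2$, $x^2+y^2$ and $\lambda_1\lambda_2$ vary there by $O(\eta^2)$. Hence $\lambda_1$ and $\lambda_2$ vary by $O(\eta)$.

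*First stage.* As long as $x^2\ge\mathcal A$, we have $x^2+y^2=4r^2s^2+O(\eta^2)$. Therefore
$$\nu=\lambda_1+\lambda_2+y\ge(r-s)^2-O(\eta).$$
Whenever $|y|\le rs$, (12) gives $y'\le-r^2s^2$. So $y$ falls from $0$ to $-rs$ in finite time and cannot return. After that,
$$\big(\ln(x^2/\mathcal A)\big)'=2y+v_{\min}\le-2rs+s^2+O(\eta)\le-rs/2 .$$
Thus $x^2$ crosses $\mathcal A$ at a finite time $\tau_-$. At that time $y=-2rs+O(\eta)$, so (15) holds.

*Second stage.* While $x^2\le\mathcal A$, the eigenvalues of $v$ move by $O(\eta^2)$ by (11), so (15) persists. This cannot last forever, because $h\to0$ by Theorem 1.1. Let $\tau_+$ be the next time at which $x^2=\mathcal A$. There $2y+v_{\min}\ge0$ and $v_{\min}=\mu^2+O(\eta)$.

Up to $O(\eta)$, the number $\nu$ equals $r^2$, $s^2$ or $(r-s)^2$. Accordingly, $y$ equals $2s(r-s)$, $-2r(r-s)$ or $-2rs$. Only the first case is compatible with $2y+v_{\min}\ge0$. So at $\tau_+$ we have $y>0$ and $\{\lambda_1,\lambda_2\}=\{s^2,(r-s)^2\}+O(\eta)$.

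*Third stage.* While $y>0$, the function $x$ increases and $\nu\ge\lambda_1$. By (12) and the integrability of $A$, $y$ vanishes at a finite time $\tau_1$, which is a bounce. By (13), $x^2\ge3\mu^4$ at $\tau_0$ and $\tau_1$, so $y'\le-\mu^4$ there. Taking square roots of $\lambda_1,\lambda_2$ gives the first bound in (14).

In all three stages $v_{\min}\ge\mu^2-O(\eta)$, so the interval on which we work does contain $\tau_1$. There is no bounce in the second stage, since (13) would force $x^2\ge\mu^4/2>\mathcal A$.

Finally, $\ln x^2$ drops by at least $0.92\,W(\tau_0)$ on $[\tau_0,\tau_-]$, with speed at most $8r^2$. Hence $\tau_--\tau_0\ge W(\tau_0)/(10r^2)$. Since $W'\ge\mu^2/2$, the second bound in (14) follows. ∎

Formula (15) says that between the bounces the eigenvalues of $K/\operatorname{tr}K$ are close to the Kasner exponents $(-u,\,1+u,\,u+u^2)/(1+u+u^2)$ with $u=r_1/s_1$.

**Remark 4.2.** The two bounces are simple zeros of $y$, and at intermediate times either $x^2<A$ or $y\ne0$. So $\tau_1$, $r_1$ and $s_1$ depend continuously on the initial data.

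### 4.2. Comparing orbits.

Fix $\theta\in\mathcal D_B$ and a solution with a bounce at $\tau_0=0$, where $A\le A_B$ and $1/B\le r\le1$. A subscript $n$ refers to the $n$th bounce $\tau_n$. We undo the Euclidean algorithm by setting
$$z_n=L_n(r_n,s_n)=\kappa_n\cdot(1,\phi_n).$$
Let $\delta_n=\delta\,10^{-n}$, where $\delta=\delta(B)\le1/(20B)$ is so small that
$$2^n\delta_n\le\tfrac1{100}\min(\bar\mu_n,\bar\mu_{n+1})\quad\text{for all }n. \tag{16}$$
This is possible by Remark 2.2. Call the solution *$n$-admissible* if the bounces $\tau_0,\dots,\tau_n$ exist and $|\phi_j-\theta|\le\delta_j$ for all $j\le n$.

**Lemma 4.2.** *Let $A_B$ be small enough. For an $n$-admissible solution, Lemma 4.1 applies at $\tau_n$, we have $T(r_n,s_n)=T_n(r_n,s_n)$, and*
$$\mu_n\ge c_B4^{-n},\qquad\frac{\mu_n}{r_n}\ge\frac{c_B}{(n+1)^2},\qquad W_n\ge c_BW_0(n+1)^{10}, \tag{17}$$
$$|z_{n+1}-z_n|\le\mathcal A_n^{1/4}. \tag{18}$$

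By the last bound in (17), any fixed expression $C_Be^{C_Bn}$ is at most $\mathcal A_n^{-1/100}$ once $A_B$ is small. We use this freely to absorb powers of $2^n$, $1/\delta_n$ and $1/\mu_n$.

*Proof.* Assume the lemma for all $j<n$. By (17) and (18), $|z_n-z_0|$ is as small as we wish, so $1/(2B)\le\kappa_n\le2$. Admissibility gives
$$|\kappa_n^{-1}(r_n,s_n)-(\bar r_n,\bar s_n)|\le2^n\delta_n .$$
By (16), $r_n-2s_n$ has the sign of $\bar r_n-2\bar s_n$, and $\mu_n/r_n\ge\frac34\,\bar\mu_n/\bar r_n$. Remark 2.2 now gives the first two bounds in (17).

The same remark provides at least $c_Bn^{1/3}-2$ earlier steps with $\mu_j/r_j\ge\frac14$. By (14), each of them multiplies $W$ by at least $1+\frac1{320}$. This gives the third bound in (17).

By (14), the numbers $r_0,\dots,r_n$ decrease, so $r_n\le1$. By (17), $\mu_n\ge\mathcal A_n^{1/50}$. Thus Lemma 4.1 applies, and
$$|z_{n+1}-z_n|\le2^{n+1}\mathcal A_n^{1/3}\le\mathcal A_n^{1/4}.\qquad∎$$

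For Theorem 1.3 we need a differentiated form of (18).

**Proposition 4.1.** *In the family of Theorem 1.3, at every $n$-admissible value of $\zeta$,*
$$\Big|\frac d{d\zeta}(z_{n+1}-z_n)\Big|\le\mathcal A_n^{1/4}.$$

The proof is given in §6.

## 5. Existence of Mixmaster solutions.

*Proof of Theorem 1.2.* We construct nested closed parameter intervals $J_n$ consisting of $n$-admissible solutions, such that $\phi_n$ takes the values $\theta\pm\delta_n$ at the two endpoints of $J_n$.

We have $\phi_0=s/r$ and $\frac1{B+1}<\theta<1-\frac1{4B+2}$. So $[\theta-\delta_0,\theta+\delta_0]\subset I_B$, and $J_0$ exists.

Given $J_n$, the function $\phi_{n+1}$ is defined and continuous on it, by Lemma 4.2 and Remark 4.2. By (18), $|\phi_{n+1}-\phi_n|\le\delta_{n+1}$. Hence $\phi_{n+1}$ is below $\theta-\delta_{n+1}$ at one endpoint of $J_n$ and above $\theta+\delta_{n+1}$ at the other. This yields $J_{n+1}$.

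A solution in $\bigcap J_n$ is admissible for all $n$. Since $W_n\to\infty$, its bounces accumulate only at the singularity. By (17) and (18), $z_n$ converges to a vector $\kappa(1,\theta)$, and
$$|z_n-\kappa(1,\theta)|\le\mathcal A_n^{1/5},\qquad|(r_n,s_n)-\kappa(\bar r_n,\bar s_n)|\le\mathcal A_n^{1/6}. \tag{19}$$
So $r_n/s_n-u_n\to0$, faster than any exponential in $n$. On $[\tau_n,\tau_{n+1}]$,
$$\Omega=12U/h^2\le C\mathcal A_n/\mu_n^4\to0.\qquad∎$$

*Proof of Theorem 1.3.* Let $\epsilon>0$ be small, and take $x_2$ small in terms of $\epsilon$ as well. We have $z_0=r(1,\zeta)$. Summing (18) and Proposition 4.1, we find that at every $n$-admissible $\zeta$,
$$|d\phi_j/d\zeta-1|\le\epsilon,\qquad j\le n+1. \tag{20}$$
By induction, the $n$-admissible parameters form a single interval $J_n(\theta)$, which $\phi_n$ maps onto $[\theta-\delta_n,\theta+\delta_n]$. These intervals have exactly one common point $\zeta(\theta)$. The corresponding solution follows $\theta$, and (19) gives
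$$|\phi_n(\zeta(\theta))-\theta|\le\epsilon\,\delta_n\quad\text{for all }n. \tag{21}$$

Let $\theta'\in\mathcal D_B$ with $\theta'\ne\theta$. We claim that
$$\zeta(\theta)-\zeta(\theta')=(1+O(\epsilon))(\theta-\theta'). \tag{22}$$
If $|\theta-\theta'|>\delta_0/2$, this follows from (21) with $n=0$.

Otherwise choose $n$ with $\delta_{n+1}/2<|\theta-\theta'|\le\delta_n/2$. By (16), $\theta$ and $\theta'$ have the same matrices $T_0,\dots,T_n$. So they define the same functions $\phi_0,\dots,\phi_n$. By (21) for $\theta'$, the point $\zeta(\theta')$ lies in $J_n(\theta)$. Again by (21),
$$\phi_n(\zeta(\theta))-\phi_n(\zeta(\theta'))=(1+O(\epsilon))(\theta-\theta'),$$
and (20) gives (22).

Choose $\epsilon$ so that the error in (22) is at most $1/B$. The set $\{a_k\ge j\}$ has Lebesgue measure at most $2/j$, so $|\mathcal D_B|\ge1-4/B$. Hence $|Z|\ge(1-1/B)(1-4/B)\ge1-5/B$. ∎

*Proof of Corollary 1.1.* By Theorem 1.3, the law of $\theta$ is absolutely continuous. The first statement is therefore the ergodic theorem for the Gauss map $\mathcal G$.

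Let $\hat{\mathcal G}$ be the natural extension of $\mathcal G$. It acts on pairs $\hat\alpha=(\alpha^-,\alpha^+)\in(0,1)^2$ by
$$\hat{\mathcal G}\hat\alpha=\big((a_1+\alpha^-)^{-1},\ \mathcal G\alpha^+\big),$$
where $a_1$ is the first digit of $\alpha^+$. Its invariant density is proportional to $(1+\alpha^-\alpha^+)^{-2}$. The special flow over $\hat{\mathcal G}$ with roof $\varphi=\ln(a_1+\alpha^-)$ is mixing; see Sinai and Ulcigrai [22, Proposition 3.1] and [6]. We pass from mixing to a limit law by the thickening argument of [22].

Put $\psi=-\ln\alpha^+$ and $b=\ln(1+\alpha^-\alpha^+)$. Direct computation gives $\varphi-\psi=b-b\circ\hat{\mathcal G}$. So the special flow $\Phi$ with roof $\psi$ is isomorphic to the previous one, and is also mixing. For its invariant probability measure, the set $\{a_1=j\}$ has the measure stated in the corollary.

Let $S_k=\sum_{i<k}\psi(\mathcal G^i\theta)$. By (19), at every bounce of era $k$,
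$$s=\kappa e^{-S_k}(1+o(1))\quad\text{as }k\to\infty,$$
uniformly in $\theta$. Take $\hat\alpha=(\alpha^-,\theta)$ with $\alpha^-$ uniform, and let $\xi$ be uniform in $[0,\eta]$, both independent of $\theta$. The point $\Phi_{\ln\kappa+\xi}(\hat\alpha,0)$ has an absolutely continuous law. By mixing, the law of
$$X_R=\Phi_{\ln R+\ln\kappa+\xi}(\hat\alpha,0)$$
converges to the invariant measure on every measurable set.

Outside an event of limiting probability $O(\eta)$, the orbit of $X_R$ does not meet the base within time $2\eta$. In that case, if $X_R$ lies over $\hat{\mathcal G}^{k-1}\hat\alpha$, then
$$S_{k-1}+\eta\le\ln(\kappa R)\le S_k-\eta .$$
For large $R$ this forces $k_R=k$, so $a_{k_R}$ is the first digit at $X_R$. Letting $\eta\to0$ completes the proof. ∎

## 6. Dependence on the initial data.

The vector field (3) has a very large Lipschitz constant when $g$ is strongly anisotropic. We avoid this difficulty by weighting each component of the momentum by the corresponding area.

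*Proof of Proposition 4.1.* Write $g=\operatorname{diag}(g_1,g_2,g_3)$ and $v=\operatorname{diag}(v_1,v_2,v_3)$. For $\{i,j,l\}=\{1,2,3\}$ put
$$A_l=\sqrt{g_ig_j}=e^{-w_l},\qquad q_l=A_lp_l .$$
Then $E=\sqrt{m^2V^2+|q|^2}$ and $|q|\le M\mathcal A$. The system becomes
$$w_l'=v_l,\qquad q_l'=-v_lq_l\pm(g_i-g_j)\frac{q_iq_j}E,$$
$$v_l'=-g_l^2+A_i^2+A_j^2-\int\Big(E-\frac{q_l^2}E\Big)f\,dp .$$
We label particles by their initial momenta, so the measure $f\,dp$ does not depend on $\zeta$. The functions $q_iq_j/E$ and $E-q_l^2/E$ are homogeneous of degree one in $(mV,q)$ and smooth away from the origin. Hence they are uniformly Lipschitz.

Let $\partial$ denote the derivative in $\zeta$ at fixed $\tau$. Put $D=\mathcal A^{-1}\sup|\partial q|$, the supremum being over all particles. Then
$$|\partial v_l'|\le Cg_l^2|\partial w|+C\mathcal A\,(|\partial w|+D), \tag{23}$$
$$D'\le CxD+C(|\partial v|+x|\partial w|).$$
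In the second inequality, the damping term $-v_lq_l$ compensates for the decay of $\mathcal A$.

The weight $\ell=h/\sqrt W$ is decreasing, and $x\le\ell+x^2/\ell$. So the quantity $\mathcal N=|\partial v|+\ell\,(|\partial w|+D)$ satisfies
$$\mathcal N'\le C\Big(\ell+\frac{x^2+\mathcal A}{\ell}\Big)\mathcal N .$$
By Remark 4.1, $\mathcal N(0)\le C_B$.

Let $\tau\in[\tau_j,\tau_{j+1}]$ with $j\le n$. By Lemma 4.1 and (17), on $[0,\tau]$ we have
$$c_B16^{-j}\le h\le C_B(j+1)^4v_{\min}=C_B(j+1)^4W' .$$
By Lemma 3.1, $x^2\le-Ch'$. With $W=W(\tau)$, it follows that
$$\int_0^\tau\ell\le C_B(j+1)^4\sqrt W,\qquad\int_0^\tau\frac{x^2}\ell\le C_B(j+1)\sqrt W,$$
$$\int_0^\tau\frac{\mathcal A}\ell\le\sqrt W\sum_{i\le j}\frac{4\mathcal A_i}{\mu_i^4}\le\sqrt W .$$
By (17), $(j+1)^4\sqrt W\le C_BW/\sqrt{W_0}$. For $W_0$ large, Gronwall's inequality therefore gives
$$|\partial w|+|\partial v|+D\le\mathcal A^{-1/20}\qquad\text{on }[0,\tau_{n+1}]. \tag{24}$$
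Since $y'\le-\mu_n^4$ at $\tau_n$ and $\tau_{n+1}$, these times are smooth in $\zeta$, with
$$|d\tau_j/d\zeta|\le\mathcal A_j^{-1/10},\qquad j=n,\ n+1 .$$

Number the axes so that $x=g_1$, $v_2=r_n^2$ and $v_3=s_n^2$ at $\tau_n$. The proof of Lemma 4.1 shows that $x=g_1$ in the first stage and $x=g_2$ in the third. Fix a time $\tau_*$ in the second stage. Then $g_l^2\le\mathcal A$

- for $l=2,3$ on $[\tau_n,\tau_*]$,
- for $l=1,3$ on $[\tau_*,\tau_{n+1}]$.

In these four cases $v_l'=O(\mathcal A)$, and $\partial v_l'=O(\mathcal A^{19/20})$ by (23) and (24). So the four corresponding increments of $v_l$ are $O(\mathcal A_n^{4/5})$. The same bound holds for their total derivatives in $\zeta$, including the contributions of the moving endpoints. By (4) and (24), it also holds for $Q(\tau_*)$ and its derivative. Call these five quantities the *errors*. The same estimates give $|d(r_n,s_n)/d\zeta|\le\mathcal A_n^{-1/10}$.

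At $\tau_*$, (9) and (15) give
$$v_1=v_2+v_3-\sqrt{4v_2v_3-Q}.$$
At $\tau_{n+1}$ we have $\{r_{n+1}^2,s_{n+1}^2\}=\{v_1,v_3\}$, in the order prescribed by $T_n$. Thus $(r_{n+1},s_{n+1})$ is an explicit function of $(r_n,s_n)$ and the errors. It equals $T_n(r_n,s_n)$ when the errors vanish. It is built from square roots of quantities at least $c\mu_n^4$, so its first and second derivatives are bounded by a fixed power of $1/\mu_n$. By the chain rule,
$$\Big|\frac d{d\zeta}\big((r_{n+1},s_{n+1})-T_n(r_n,s_n)\big)\Big|\le C\mu_n^{-C}\mathcal A_n^{4/5-1/10}\le\mathcal A_n^{1/2}.$$
Multiplying by $L_{n+1}$ completes the proof. ∎

## 7. Concluding Remark.

Theorem 1.1 holds for all solutions. Theorem 1.3, however, gives only a set of large relative measure, and only under reflection symmetry. We have not proved that almost every solution follows an orbit of the Kasner map. Brehm's vacuum argument [4] relies on a volume form on a finite dimensional phase space, which is not available when $f$ is an unknown.

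The eras not covered by Lemma 4.1 also differ from those in vacuum. By (7), $v_{\min}\ge cA/h$, so collisionless matter limits how closely a solution can approach the flat Kasner state. It would be interesting to describe the resulting modification of the Kasner map, and to decide whether almost every solution experiences it only finitely often. A general account of such questions for vacuum and perfect fluids is given in [7].

## References

[1] F. Béguin, Aperiodic oscillatory asymptotic behavior for some Bianchi spacetimes, *Class. Quantum Grav.* 27 (2010), 185005.

[2] F. Béguin and T. Dutilleul, Chaotic dynamics of spatially homogeneous spacetimes, *Comm. Math. Phys.* 399 (2023), 737–927.

[3] V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, Oscillatory approach to a singular point in the relativistic cosmology, *Adv. Phys.* 19 (1970), 525–573.

[4] B. Brehm, Bianchi VIII and IX vacuum cosmologies: Almost every solution forms particle horizons and converges to the Mixmaster attractor, arXiv:1606.08058.

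[5] S. Calogero and J. M. Heinzle, Oscillations toward the singularity of LRS Bianchi type IX cosmological models with Vlasov matter, *SIAM J. Appl. Dyn. Syst.* 9 (2010); arXiv:1011.3982.

[6] E. I. Dinaburg and Ya. G. Sinai, Statistics of solutions of the integer equation $ax-by=\pm1$, *Funct. Anal. Appl.* 24 (1990).

[7] J. M. Heinzle and C. Uggla, Mixmaster: fact and belief, *Class. Quantum Grav.* 26 (2009); arXiv:0901.0776.

[8] J. M. Heinzle and C. Uggla, Dynamics of the spatially homogeneous Bianchi type I Einstein–Vlasov equations, *Class. Quantum Grav.* 23 (2006).

[9] J. M. Heinzle and C. Uggla, A new proof of the Bianchi type IX attractor theorem, *Class. Quantum Grav.* 26 (2009); arXiv:0901.0806.

[10] I. M. Khalatnikov, E. M. Lifshitz, K. M. Khanin, L. N. Shchur and Ya. G. Sinai, On the stochasticity in relativistic cosmology, *J. Stat. Phys.* 38 (1985), 97–114.

[11] S. Liebscher, J. Härterich, K. Webster and M. Georgi, Ancient dynamics in Bianchi models: approach to periodic cycles, *Comm. Math. Phys.* 305 (2011), 59–83.

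[12] S. Liebscher, A. D. Rendall and S. B. Tchapnda, Oscillatory singularities in Bianchi models with magnetic fields, *Ann. Henri Poincaré* 14 (2013), 1043–1075.

[13] C. W. Misner, Mixmaster universe, *Phys. Rev. Lett.* 22 (1969), 1071–1074.

[14] O. Perron, Über Stabilität und asymptotisches Verhalten der Integrale von Differentialgleichungssystemen, *Math. Z.* 29 (1929), 129–160.

[15] M. Reiterer and E. Trubowitz, The BKL conjectures for spatially homogeneous spacetimes, arXiv:1005.4908.

[16] A. D. Rendall, Cosmic censorship for some spatially homogeneous cosmological models, *Ann. Physics* 233 (1994), 82–96.

[17] A. D. Rendall, The initial singularity in solutions of the Einstein–Vlasov system of Bianchi type I, *J. Math. Phys.* 37 (1996), 438–451.

[18] A. D. Rendall and K. P. Tod, Dynamics of spatially homogeneous solutions of the Einstein–Vlasov equations which are locally rotationally symmetric, *Class. Quantum Grav.* 16 (1999), 1705–1726.

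[19] A. D. Rendall and C. Uggla, Dynamics of spatially homogeneous locally rotationally symmetric solutions of the Einstein–Vlasov equations, *Class. Quantum Grav.* 17 (2000), 4697–4713.

[20] H. Ringström, The Bianchi IX attractor, *Ann. Henri Poincaré* 2 (2001), 405–500.

[21] H. Ringström, Cosmology, the big bang and the BKL conjecture, *C. R. Mécanique* 353 (2025), 53–78.

[22] Ya. G. Sinai and C. Ulcigrai, Renewal-type limit theorem for the Gauss map and continued fractions, *Ergodic Theory Dynam. Systems* 28 (2008), 643–655.

[23] *Proof of the Belinski–Khalatnikov–Lifshitz conjecture*, preprint, arXiv:2612.51146.
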